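\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sw}{{\rm sw}}
\newcommand{\dig}{{\rm dig}}
\newcommand{\Lip}{{\rm Lip}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Ideal glass states for nearest-neighbor models\\ on the cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that amorphous long-range order exists at positive temperature in
three dimensions, for translation-invariant nearest-neighbor interactions without
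quenched disorder or hard constraints. The low temperature free state of an
explicit rotator model on $\Z^3$ is exponentially mixing of all orders. Yet its
Edwards-Anderson parameter is close to one, and it decomposes into a continuum of
non-periodic extremal states without Bragg peaks. We also construct a finite-spin
model with such a state. The extremal states are told apart by \emph{branch
overlaps}, an order parameter introduced for spin models on trees.
\end{abstract}

\tableofcontents

\section{Introduction}

An ideal glass is an equilibrium phase which looks like a liquid to every
correlation function, but in which the spins are frozen around an irregular
pattern. Whether such \emph{amorphous long-range order} can occur at positive
temperature, in finite dimension and for short-range interactions without quenched
disorder, is an old question in the theory of glasses, see \cite{BB,KL,Sasa} and
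\cite[Question 3]{vE}. A weaker form is Ruelle's question on the existence of
turbulent crystals \cite{Rue}.

Recall that an extremal translation-invariant Gibbs measure $\mu$ on $\Z^d$ is
\emph{mixing of all orders}: for all $k$ and all local observables,
\begin{equation}\label{mix}
\mu\Big(\prod_{j=1}^k f_j\circ\tau_{x_j}\Big)-\prod_{j=1}^k\mu(f_j)\longrightarrow0
\qquad\text{as }R:=\min_{j\ne l}|x_j-x_l|\to\infty .
\end{equation}
In a ferromagnet, a crystal or a quasicrystal, the symmetric state is not
extremal, and this is detected by the failure of \eqref{mix} for $k=2$. We take
the existence problem for amorphous order in the following strong form.
\emph{Is there a bounded, finite-range, translation-invariant interaction on
$\Z^d$ with a Gibbs measure which satisfies \eqref{mix} for all $k$ and is not
extremal?}

On a tree this happens already for the free Ising state at low temperature. Its
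decomposition into glassy states was studied by Gandolfo, Maes, Ruiz and Shlosman
\cite{GMRS}. Coquille, K\"ulske and Le Ny \cite{CKL} proved that the decomposition
has no atoms for a large class of ferromagnetic finite-spin models, and Jiang and
Lang \cite{JL} did so for the Potts model in the whole non-extremal regime.

On the lattice, the closest result is due to Slawny \cite{Sla}, who found Gibbs
states which are mixing ($k=2$) but not extremal. The natural source of such
examples is a broken group of spin flips of Ledrappier's type \cite{Led}. It
cannot give all orders, since a zero-entropy action by automorphisms of a
non-trivial totally disconnected compact abelian group is never mixing of all
orders \cite[\S27]{Sch}. The non-periodic Gibbs states of van Enter and
Mi\c{e}kisz \cite{EM} (infinite range) and of Mi\c{e}kisz and Taati \cite{MT}
(finite range, $d=4$) are built on non-mixing ground states. Sasa \cite{Sasa} gave
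numerical evidence for a glass phase in a model with $128$ states on $\Z^3$. We
know of no earlier example which is mixing of all orders, even without a rate.

In this paper we answer the question positively in $d=3$, with exponential rates.
The spins are angles $\theta_x\in\R/\Z$, and the interaction favors
\[
\theta_{x+e_1}=2\theta_x,\qquad\theta_{x+e_2}=3\theta_x,\qquad\theta_{x+e_3}=5\theta_x .
\]
For the Villain form of this interaction we show that the low temperature free
state $\mu$ satisfies \eqref{mix} with an error $O(e^{-c_kR})$, and that
\begin{equation}\label{glassy}
\mu\otimes\mu\big(\{(\eta,\eta'):\pi(\cdot|\eta)\perp\pi(\cdot|\eta')\}\big)=1,
\end{equation}
where $\pi(\cdot|\eta)$ is the extremal state selected by the boundary condition
$\eta$ at infinity. We obtain a Gibbs measure with the same two properties for a
finite-spin model with strictly positive transfer matrices, and, without a rate,
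for the cosine interaction.

Our strategy comes from \cite{CKL}. A random reference configuration $\omega$ is
treated as quenched disorder, thermal fluctuations are described by contours
relative to $\omega$, and the overlap with $\omega$ along a branch serves as a
tail-measurable order parameter. On a tree this works because contours have no
interior and can be erased one at a time. In our model contours are vortex loops,
and an exactness property of a twisted cochain complex allows us to erase them in
the same way. Arithmetic then shows that the reference configuration is
invisible to correlation functions. Here we follow Schmidt and Ward \cite{SW},
who derived multiple mixing from the theory of $S$-unit equations, and B\'enard
and Varj\'u \cite{BV}, who obtained exponential rates on nilmanifolds from the
subspace theorem. The idea that breaking an exponentially modulated $U(1)$
symmetry gives a glass without disorder appears in the numerical study
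\cite{ExpU} of the ground states of a quantum spin model.

These are existence results, and we state their limits. The models have an exact
degeneracy, and we do not claim stability under general perturbations. The rotator
models also have periodic states, just as the free state on a tree coexists with
the plus and minus states. We say nothing about the nature of the transition, nor
about molecular glass formers.

Section \ref{sec-def} introduces the models and the tools. The results are in
Section \ref{sec-res} and their proofs in Section \ref{sec-proofs}.

\section{Definitions and tools}\label{sec-def}

\subsection{Models}

Let $|x|$ be the supremum norm on $\Z^3$, let $\Lambda_r=[-r,r]^3$, and let
$(\tau_x\eta)_y=\eta_{x+y}$. The spin space $\Omega_0$ is either finite, with
counting measure, or the circle $\T=\R/\Z$, with Lebesgue measure. We write
$\|s\|$ for the distance from $s$ to $\Z$. A \emph{nearest-neighbor model} is given
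by three continuous functions $Q_i:\Omega_0^2\to(0,\infty)$. Its Gibbs measures are
the solutions of the DLR equations for the weights
\[
\prod_{x}\prod_{i=1}^3Q_i(\eta_x,\eta_{x+e_i}).
\]
Throughout, $(p_1,p_2,p_3)=(2,3,5)$ and $p^x=2^{x_1}3^{x_2}5^{x_3}$. The
\emph{rotator models} have $\Omega_0=\T$ and
$Q_i(\theta,\theta')=W(\theta'-p_i\theta)$, where
\[
W(s)=\sum_{n\in\Z}e^{-\beta(s+n)^2/2}\quad\text{(Villain)},\qquad
W(s)=e^{\beta\cos2\pi s}\quad\text{(cosine)}.
\]
In both cases $\max W/\min W\to1$ as $\beta\downarrow0$. By Dobrushin's criterion
\cite[Chapter 8]{Geo} the Gibbs measure is therefore unique at high temperature.

An \emph{observable} is a function of finitely many spins, required to be Lipschitz
if $\Omega_0=\T$. In that case $\|f\|_\Lip$ is the sum of $\sup|f|$ and the
Lipschitz constant for the distance $\sum_x\|\theta_x-\theta'_x\|$. Positive
constants $C,c$ may change from line to line, and never depend on the volume.

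\subsection{Extremal decomposition and ideal glass states}

For each model there is a tail-measurable kernel $\pi(\cdot|\eta)$ which, for
\emph{every} Gibbs measure $\mu$, is a version of $\mu$ conditioned on the tail
$\sigma$-algebra and is $\mu$-a.s.\ an extremal Gibbs measure. Its law $\alpha_\mu$
under $\mu$ is the extremal decomposition measure. Two extremal Gibbs measures are
equal or mutually singular. See \cite[Chapter 7]{Geo}.

\begin{defn}
A Gibbs measure is \emph{glassy} if it satisfies \eqref{glassy}. It is an
\emph{ideal glass state} if it is moreover translation-invariant and mixing of all
orders. It is \emph{exponentially mixing of all orders} if for each $k$ there is
$c_k>0$ such that the left side of \eqref{mix} is $O(e^{-c_kR})$ for all
observables $f_1,\dots,f_k$.
\end{defn}

\subsection{Ground states and sums of $S$-units}

The ground states of the rotator models form the compact group
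\[
X=\{\omega\in\T^{\Z^3}:\omega_{x+e_i}=p_i\omega_x\text{ for all }x,i\}.
\]
Let $\lambda$ be its Haar probability measure, which is translation-invariant.
Adding $\omega\in X$ to the spins maps Gibbs measures to Gibbs measures. For
finitely supported $m:\Z^3\to\Z$ put
\[
\chi_m(\theta)=e^{2\pi{\rm i}\sum_xm_x\theta_x},\qquad m(p)=\sum_xm_xp^x .
\]
Suppose that $m(p)=0$. View $m$ as a Laurent polynomial in $u_1,u_2,u_3$, multiply
it by a monomial, and divide with remainder by the monic polynomials $u_i-p_i$.
This shows that
\begin{equation}\label{neutral}
m=\sum_{x,i}J_i(x)\,(\delta_{x+e_i}-p_i\delta_x)
\end{equation}
with finitely many non-zero integers $J_i(x)$, so that $\chi_m=1$ on $X$. If
$m(p)\neq0$, then $\chi_m$ is non-trivial on the elements $(ap^x\bmod1)_x$ of $X$,
$a\in\R$. Hence
\begin{equation}\label{haar}
\lambda(\chi_m)=1_{m(p)=0}.
\end{equation}
In particular each $\omega_x$ is uniform under $\lambda$.

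We use the following special case of a theorem of Evertse. For an integer $z\ne0$,
let $z^*$ be the largest divisor of $z$ which is prime to $30$.

\begin{thm}[\cite{Eve}, Corollary 1]\label{thm-eve}
For each $l\ge2$ there are only finitely many tuples of non-zero integers
$(z_1,\dots,z_l)$ with greatest common divisor $1$, with sum zero, with no
vanishing proper subsum, and with $\prod_jz_j^*\le(\max_j|z_j|)^{1/2}$.
\end{thm}

\section{Results}\label{sec-res}

\subsection{The free state of the Villain model is an ideal glass}

For the rotator models we define the Edwards-Anderson parameter by
\[
q_{\rm EA}^\mu={\rm Var}_\mu\big(\pi(e^{2\pi{\rm i}\theta_0}|\cdot)\big)\in[0,1].
\]

\begin{thm}\label{thm-villain}
There is $\beta_0$ such that for all $\beta\ge\beta_0$ the Villain measures on
$\Lambda_L$ with free boundary conditions converge, as $L\to\infty$, to a Gibbs
measure $\mu$ with the following properties.
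\begin{enumerate}
\item $\mu$ is translation-invariant and exponentially mixing of all orders, and
$\mu(e^{2\pi{\rm i}(\theta_x-\theta_y)})=0$ for all $x\neq y$.
\item $\mu$ is glassy, and $q^\mu_{\rm EA}\to1$ as $\beta\to\infty$.
\end{enumerate}
\end{thm}

\subsection{Finite-spin and cosine models}

\begin{thm}\label{thm-finite}
There is a nearest-neighbor model on $\Z^3$, with a finite spin space and strictly
positive transfer matrices, which has an ideal glass state that is exponentially
mixing of all orders.
\end{thm}

The transfer matrices are constructed in Section \ref{sec-finite}. Like the Villain
weights, they form a one-parameter family which is not of the form
$e^{-\beta\Phi}$ for one potential $\Phi$. The next result concerns the fixed
Hamiltonian $-\sum_{x,i}\cos2\pi(\theta_{x+e_i}-p_i\theta_x)$.

\begin{thm}\label{thm-cos}
For all large $\beta$ the cosine model has an ideal glass state $\mu$, and
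$q^\mu_{\rm EA}\to1$ as $\beta\to\infty$.
\end{thm}

\subsection{Amorphous order of the extremal states}

\begin{cor}
Let $\mu$ be any of these three states.
\begin{enumerate}
\item $\alpha_\mu$ has no atoms, and $\alpha_\mu$-almost no extremal state is
invariant under a non-zero translation.
\item The point-to-set correlation length is infinite: for some observable $f$,
$\inf_r{\rm Var}_\mu\big(\mu(f\,|\,\eta_x,\,x\notin\Lambda_r)\big)>0$.
\item For every observable $f$, the spectral measure of the frozen profile
$x\mapsto\pi(f\circ\tau_x|\eta)-\mu(f)$ has no atoms. In Theorems
\ref{thm-villain} and \ref{thm-finite} it has a bounded density.
\end{enumerate}
\end{cor}

\begin{proof}
An atom of $\alpha_\mu$ would contradict \eqref{glassy}. So $\pi(f|\cdot)$ is
non-constant for some $f$, and Jensen's inequality gives the second claim. We have
$\pi(f\circ\tau_x|\cdot)=\pi(f|\cdot)\circ\tau_x$ a.s., and $\tau_x$ is ergodic for
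$x\ne0$. If $\pi(\cdot|\eta)$ were $\tau_x$-invariant with positive probability, it
would be so almost surely, and every $\pi(f|\cdot)$ would be constant. Finally, the
translates of $\pi(f|\cdot)-\mu(f)$ are orthogonal to those of $f-\pi(f|\cdot)$.
The spectral measure of the profile is thus dominated by that of $f-\mu(f)$. The
latter has no atoms under mixing, and a bounded density under exponential mixing.
\end{proof}

\subsection{Branch overlaps and structure of the proofs}

In all three models there is an angle field of the form $\theta=\omega+\xi$. The
reference configuration $\omega$ has law $\lambda$, and the thermal noise $\xi$ is
independent of it, with a translation-invariant law $\nu$. We write $\lambda*\nu$
for the law of $\theta$. Following \cite{CKL}, with a half-line in place of a
branch of the tree, we define the \emph{branch overlap}
\[
\underline\phi^\omega=\liminf_{n\to\infty}\frac1{n^2}\sum_{j=1}^{n^2}
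\cos2\pi(\theta_{je_1}-\omega_{je_1}).
\]

\begin{prop}[Branch overlap]\label{prop-overlap}
Consider a nearest-neighbor model and a measurable map
$\eta\mapsto\theta\in\T^{\Z^3}$ such that changing finitely many spins changes
finitely many $\theta_{je_1}$. Let $\nu$ be translation-invariant and mixing, with
$\varrho:=\nu(\cos2\pi\xi_0)>0$. Let $(\mu^\omega)$ be a measurable family such
that, for $\lambda$-a.e.\ $\omega$, $\mu^\omega$ is a Gibbs measure under which
$\theta-\omega$ has law $\nu$. Put $\mu=\int\mu^\omega\lambda(d\omega)$. Then for
$\lambda$-a.e.\ $\omega$,
\[
\underline\phi^\omega=\varrho\quad\mu^\omega\text{-a.s.},\qquad
\underline\phi^\omega=0\quad\mu\text{-a.s.}
\]
Moreover $\mu$ is glassy, and
${\rm Var}_\mu\big(\pi(e^{2\pi{\rm i}\theta_0}|\cdot)\big)\ge\varrho^2$.
\end{prop}

Sections \ref{sec-contours} and \ref{sec-gas} introduce contours and construct
$\nu$. Section \ref{sec-mixing} shows that $\lambda*\nu$ inherits the mixing
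properties of $\nu$, and Section \ref{sec-overlap} proves Proposition
\ref{prop-overlap}. The last three sections treat the three models. For finite
spins we expand the angles in base $5$. The carries of this expansion obey hard
constraints, which we remove by conjugating the transfer matrices.

\section{Proofs}\label{sec-proofs}

\subsection{Twisted cochains and contours}\label{sec-contours}

A $k$-cell is a cube $x+[0,1]^I$ with $I\subset\{1,2,3\}$ and $|I|=k$. Distances
between cells are measured between their base points $x$. A $k$-cochain is a
function $f_I(x)$ on $k$-cells. Put $\nabla_if(x)=f(x+e_i)-p_if(x)$, and define $D$
on cochains of degree $0,1,2$ by
\[
(Df)_i=\nabla_if,\quad(Dn)_{ij}=\nabla_in_j-\nabla_jn_i,\quad
Dq=\nabla_1q_{23}-\nabla_2q_{13}+\nabla_3q_{12}.
\]
Then $D^2=0$. A cochain in the kernel of $D$ is called closed. Note that
\eqref{neutral} reads $m=D^*J$.

Let $B$ be a box with non-empty interior. The \emph{free} complex $C_{\rm f}(B)$
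consists of the cochains defined on the cells contained in $B$. The \emph{wired}
complex $C_{\rm w}(B)$ consists of the cochains on $\Z^3$ supported on cells
contained in $B$ but not in its boundary. In either complex, let $D^*$ be the
$\ell^2$-adjoint of $D$ and let $\Delta=DD^*+D^*D$, which commutes with $D$ and
$D^*$. Put $\kappa=\log(61/60)$.

\begin{lemma}\label{lem-exact}
Both complexes are exact in degrees $1$ and $2$, over $\Z$ and over $\R$. In these
degrees, and in degree $0$ of the wired complex, $1\le\Delta\le61$, and
$G=\Delta^{-1}$ satisfies $|G(P,P')|\le e^{-\kappa|P-P'|}$. As $B\uparrow\Z^3$, the
entries of $G$ converge to translation-invariant limits which do not depend on the
boundary condition.
\end{lemma}

\begin{proof}
Each complex is the tensor product of three one-dimensional complexes, given by
$\nabla_i$ from vertices to edges. The coefficient of $f(x+e_i)$ in $\nabla_if(x)$
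is $1$. Hence, over $\Z$, the free map is surjective with kernel $\Z$, and the
wired map is injective with cokernel $\Z$. Each factor is thus the direct sum of an
isomorphism and of one copy of $\Z$, in degree $0$ (free) or $1$ (wired). The
product has cohomology only in degree $0$ (free) or $3$ (wired).

The operator $\Delta$ is the sum of the three one-dimensional Laplacians, which lie
between $0$ and $(p_i+1)^2$. On wired vertices and on free edges they are at least
$(p_i-1)^2\geq1$. Each case in the statement has at least one such factor. Since
$\Delta$ has range one, the remaining claims follow from
$G=\frac1{61}\sum_{j\ge0}(1-\Delta/61)^j$.
\end{proof}

In two dimensions the wired complex would not be exact in degree $2$. This is where
we need the third dimension.

\begin{defn}[Contours]
Two plaquettes are adjacent if their distance is at most $1$. A \emph{contour} is a
non-zero closed integer $2$-cochain $\gamma$ with connected support. Its size is
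$|\gamma|=\sum_P|\gamma_P|$. We write $x\in\gamma$ if $x$ is the base point of a
plaquette in the support. Two contours are \emph{compatible} if their supports are
at distance greater than $1$.
\end{defn}

The faces of a cube are pairwise adjacent. So every closed integer $2$-cochain in
$\Lambda_L$ is in a unique way a sum of compatible contours. There are at most
$C^s$ contours of size $s$ through a given point.

For a wired contour $\gamma$ in $\Lambda_L$, let $B(\gamma)$ be the bounding box of
its base points, enlarged by $1$ on every side. By Lemma \ref{lem-exact} there is
an integer cochain $n_\gamma\in C^1_{\rm w}(B(\gamma)\cap\Lambda_L)$ with
$Dn_\gamma=\gamma$. When $B(\gamma)\subset\Lambda_L$, we choose it independently of
$L$ and covariantly under translations. For a bounded $1$-cochain $n$ put
\[
\Theta n(x)=\sum_{j\ge0}5^{-j-1}n_3(x+je_3).
\]
Then $\nabla_3\Theta n=-n_3$, and $\Theta Df=-f$ for bounded $f$. We use two
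versions of the displacement of the angles caused by a contour:
\[
\psi^\sw_\gamma=-GD^*n_\gamma\quad\text{(spin-wave case)},\qquad
\psi^\dig_\gamma=\Theta n_\gamma\quad\text{(digit case)}.
\]

\begin{lemma}[Contours act locally]\label{lem-local}
In both cases $\|\psi_\gamma(x)\|\le Ce^{|\gamma|}e^{-\kappa|x-y|}$ for all
$x\in\Z^3$ and all $y\in\gamma$.
\end{lemma}

\begin{proof}
Let $t=D\psi_\gamma+n_\gamma$. In the spin-wave case $t=D^*G\gamma$. In the digit
case $t_3=0$ and $\nabla_3t_i=-\gamma_{i3}$, so that
$t_i(x)=\sum_{j\geq0}5^{-j-1}\gamma_{i3}(x+je_3)$ for $i=1,2$. In both cases
$|t_i(x)|\le C|\gamma|e^{-\kappa\dist(x,\gamma)}$.

Let $x\notin B(\gamma)$. Choose a coordinate which realizes $\dist(x,B(\gamma))$,
and a different direction $i$. Along the half-line $x+je_i$, $j\ge0$, the distance
to $B(\gamma)$ is at least $\dist(x,B(\gamma))$, and $n_\gamma$ vanishes. As
$\psi_\gamma$ is bounded, $\psi_\gamma(x)=-\sum_{j\geq0}p_i^{-j-1}t_i(x+je_i)$. Hence
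$\|\psi_\gamma(x)\|\le C|\gamma|e^{-\kappa\dist(x,B(\gamma))}$, a bound which is
trivial for $x\in B(\gamma)$. Now use $\dist(x,B(\gamma))\ge|x-y|-|\gamma|-1$.
\end{proof}

\subsection{The contour gas and the thermal noise}\label{sec-gas}

We give a closed integer $2$-cochain $q$ in $\Lambda_L$ a probability proportional
to $e^{-\beta E(q)}$, and call $\G$ its set of contours. In the spin-wave case, with
either boundary condition, $E^\sw(q)=\frac12\langle q,Gq\rangle$. In the digit
case, with wired boundary condition,
\[
E^\dig(q)=\sum_x\big(|q_{13}(x)|+|q_{23}(x)|\big)\quad
\text{if }|q_{13}|,|q_{23}|\le100\text{ everywhere},
\]
and all other $q$ are forbidden. From
$\nabla_3q_{12}=\nabla_2q_{13}-\nabla_1q_{23}$ we get
$4\|q_{12}\|_1\le4\|q_{13}\|_1+3\|q_{23}\|_1$. Therefore
$E^\dig(q)\ge\|q\|_1/2$. In both cases
\begin{equation}\label{energy}
E\Big(\sum_j\gamma_j\Big)=\sum_jE(\gamma_j)+\sum_{j<l}u(\gamma_j,\gamma_l)
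\ge\frac1{122}\sum_j|\gamma_j|
\end{equation}
for compatible contours, where $u(\gamma,\gamma')=\langle\gamma,G\gamma'\rangle$ in
the spin-wave case and $u=0$ in the digit case.

A \emph{cluster} is a finite non-empty sequence $\Gamma=(\gamma_1,\dots,\gamma_k)$
of allowed contours. Put $|\Gamma|=\sum_j|\gamma_j|$ and
$\zeta^\Gamma=\prod_j\zeta_{\gamma_j}$. The points of $\Gamma$ are those of its
contours.

\begin{lemma}\label{lem-cluster}
For large $\beta$ there are weights $w_L(\Gamma)$ such that, whenever
$|\zeta_\gamma|\le1$,
\begin{gather}
\mathbb E\prod_{\gamma\in\G}\zeta_\gamma=\exp\sum_\Gamma w_L(\Gamma)(\zeta^\Gamma-1),
\label{gen}\\
\sum_{\Gamma\ni x}|w_L(\Gamma)|\,e^{|\Gamma|+\kappa\diam(\Gamma)/2}\le\delta(\beta),
\label{kp}
\end{gather}
where $\delta(\beta)\to0$ as $\beta\to\infty$. Each $w_L(\Gamma)$ has a
translation-invariant limit as $L\to\infty$, independent of the boundary condition.
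If each $\zeta_\gamma=\zeta_\gamma^L$ converges and
$|\zeta^L_\gamma-1|\le Ce^{|\gamma|-\kappa\dist(0,\gamma)}$, one may pass to the
limit term by term in \eqref{gen}.
\end{lemma}

\begin{proof}
Let $u_{jl}=\beta u(\gamma_j,\gamma_l)$ for compatible contours and $u_{jl}=\infty$
otherwise. The Mayer weights are
\[
w_L(\Gamma)=\frac1{k!}\prod_je^{-\beta E(\gamma_j)}
\sum_{H}\prod_{jl\in H}(e^{-u_{jl}}-1),
\]
where $H$ runs over the connected graphs on $\{1,\dots,k\}$. They give \eqref{gen}
as soon as they are absolutely summable. The tree-graph inequality \cite{PY,Uel}
states that if $b_j\ge0$ and $\sum_{j<l\in I}u_{jl}\ge-\sum_{j\in I}b_j$ for all
$I$, then the sum over $H$ is at most
\[
e^{\sum_jb_j}\sum_{\text{trees }T}\prod_{jl\in T}(1-e^{-|u_{jl}|})
\]
in absolute value. By \eqref{energy} we may take
$b_j=\beta(E(\gamma_j)-|\gamma_j|/122)$. Put
\[
z(\gamma)=e^{(2-\beta/122)|\gamma|},\qquad
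g(\gamma,\gamma')=2\beta\sum_{P,P'}|\gamma_P||\gamma'_{P'}|e^{-\kappa|P-P'|/2}.
\]
For $\beta\ge1$ we have
$1-e^{-|u_{jl}|}\le g(\gamma_j,\gamma_l)e^{-\kappa\dist(\gamma_j,\gamma_l)/2}$,
also for incompatible pairs. Moreover
$\diam\Gamma\le|\Gamma|+\sum_{jl\in T}\dist(\gamma_j,\gamma_l)$ for every tree $T$.
So the summand in \eqref{kp} is at most
$\frac1{k!}\prod_jz(\gamma_j)\sum_T\prod_{jl\in T}g(\gamma_j,\gamma_l)$.

For large $\beta$, counting contours gives
$\sum_{\gamma'}g(\gamma,\gamma')z(\gamma')e^{|\gamma'|}\le|\gamma|$. Let
$S_h(\gamma)$ be the sum over trees of depth at most $h$ rooted at $\gamma$,
without the factor $z(\gamma)$. Then $S_0=1$ and
$S_{h+1}(\gamma)=\exp\sum_{\gamma'}g(\gamma,\gamma')z(\gamma')S_h(\gamma')$, so
$S_h(\gamma)\le e^{|\gamma|}$ by induction. This proves \eqref{kp} with
$\delta(\beta)=\sum_{s\ge1}C^se^{(3-\beta/122)s}$.

The weights converge by Lemma \ref{lem-exact}. Under the last assumption,
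$|\zeta^\Gamma-1|\le\min(2,Ce^{|\Gamma|-\kappa\dist(0,\Gamma)})$. By \eqref{kp},
clusters far from the origin contribute uniformly little. So do nearby clusters of
large size or diameter, and only finitely many clusters remain.
\end{proof}

With wired boundary condition, define the noise
\[
\xi=Y+\sum_{\gamma\in\G}\psi_\gamma\pmod1 .
\]
In the spin-wave case $Y\in C^0_{\rm w}(\Lambda_L)$ is an independent centered
Gaussian field with covariance $G/\beta$. In the digit case $Y=0$.

\begin{lemma}[Key Lemma]\label{lem-key}
In both cases, for large $\beta$, the law of $\xi$ converges as $L\to\infty$ to a
translation-invariant measure $\nu$, and $\nu(\|\xi_0\|)\to0$ as $\beta\to\infty$.
If $f,f'$ depend on finite sets $A,A'$ at distance $R\geq1$, then
\begin{equation}\label{cov}
|\nu(ff')-\nu(f)\nu(f')|\le C|A||A'|\,\|f\|_\Lip\|f'\|_\Lip\,e^{-cR}.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemmas \ref{lem-local} and \ref{lem-cluster} with
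$\zeta_\gamma=\chi_m(\psi_\gamma)$. They show that all Fourier coefficients of the
law of $\xi$ converge to translation-invariant limits. Differentiating \eqref{gen}
gives $\mathbb P(\gamma\in\G)=\sum_\Gamma w_L(\Gamma)\,\#\{j:\gamma_j=\gamma\}$.
Hence
\begin{equation}\label{peierls}
\mathbb E\sum_{\gamma\in\G,\ \gamma\ni y}e^{|\gamma|}\le\delta(\beta)
\quad\text{for all }y,
\end{equation}
and Lemma \ref{lem-local} yields
$\mathbb E\|\xi_0\|\le\beta^{-1/2}+C\delta(\beta)$.

We prove \eqref{cov} in finite volume. Let $\G_A$ consist of the contours of $\G$
all of whose points are within distance $R/3$ of $A$. In the argument of $f$,
replace $\G$ by $\G_A$. By Lemma \ref{lem-local} and \eqref{peierls}, this changes
$f$ by at most $C|A|\|f\|_\Lip\sum_{|y|>R/3}e^{-\kappa|y|}$ in $L^1$. Do the same
for $f'$.

Let $\zeta$ and $\zeta'$ be variables indexed by the possible contours of $\G_A$
and of $\G_{A'}$, extended by $1$ to all other contours. By \eqref{gen}, the joint
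generating function of $(\G_A,\G_{A'})$ is the product of the two marginal ones and
of
\[
\exp\sum_\Gamma w_L(\Gamma)(\zeta^\Gamma-1)(\zeta'^{\,\Gamma}-1).
\]
Only clusters containing contours of both kinds contribute, and they have diameter
at least $R/3$. By \eqref{kp}, the coefficients of the series in the exponent have
$\ell^1$-norm at most $\epsilon=4\delta(\beta)|A|(R+1)^3e^{-\kappa R/6}$. This norm
is submultiplicative. The joint law is therefore within
$\min(2,e^\epsilon-1)\le C\epsilon$ of the product law in $\ell^1$.

Under the product law, average $f$ and $f'$ over the contours. This leaves
functions of $Y_A$ and of $Y_{A'}$ with no larger Lipschitz constants. By the
Gaussian interpolation formula their covariance is at most
$\|f\|_\Lip\|f'\|_\Lip\sum_{x\in A,y\in A'}|{\rm Cov}(Y_x,Y_y)|$, and Lemma
\ref{lem-exact} concludes the proof.
\end{proof}

We denote the two limits by $\nu^\sw$ and $\nu^\dig$.

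\subsection{Decorrelation of all orders}\label{sec-mixing}

\begin{lemma}\label{lem-unit}
Let $a_1,\dots,a_k$ be integers, not all zero, with $|a_j|\le A$ and
$\sum_ja_jp^{x_j}=0$. Then $2^R\le C_kA^{2k+1}$, where
$R=\min_{j\ne l}|x_j-x_l|$.
\end{lemma}

\begin{proof}
Among the non-zero terms take a minimal vanishing subsum, say with indices
$1,\dots,l$, where $l\ge2$. Multiply by a power of $30$ to clear denominators, and
divide by the greatest common divisor. We obtain integers $z_j$ such that $z_j^*$
divides $a_j$. By Theorem \ref{thm-eve}, $\max_j|z_j|\le C_kA^{2k}$. Now
$p^{x_1-x_2}=z_1a_2/(z_2a_1)$. In lowest terms, the left side has a numerator or a
denominator of size at least $2^R$.
\end{proof}

\begin{lemma}\label{lem-mixing}
Let $\nu$ be translation-invariant and $\mu=\lambda*\nu$. If $\nu$ is mixing of all
orders, so is $\mu$. If $\nu$ satisfies \eqref{cov}, there are $C_k$ and
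$c_k\in(0,\frac13)$ such that the left side of \eqref{mix} is bounded in absolute
value by
\[
C_ke^{-c_kR}\prod_j\|f_j\|_\Lip
\]
whenever all $f_j$ depend only on the spins in $\Lambda_r$, with $r\le c_kR$.
\end{lemma}

\begin{proof}
First let the $f_j$ be trigonometric polynomials in the spins of $\Lambda_r$, of
degree at most $N$ in each variable. For each of their frequencies $m$, the number
$30^rm(p)$ is an integer of size at most $A=N(2r+1)^3900^r$. Assume that
$2^R>C_kA^{2k+1}$. By Lemma \ref{lem-unit}, $\sum_jm_j(p)p^{x_j}$ vanishes only if
all $m_j(p)$ do. By \eqref{haar} we then have, for every $\xi$,
\begin{equation}\label{factor}
\int\prod_jf_j(\tau_{x_j}(\omega+\xi))\,\lambda(d\omega)=\prod_j\bar f_j(\tau_{x_j}\xi),
\qquad\bar f:=\int f(\omega+\cdot)\,\lambda(d\omega).
\end{equation}
Here $\bar f$ depends on the same spins as $f$, $\nu(\bar f)=\mu(f)$, and
$\|\bar f\|_\Lip\le\|f\|_\Lip$. The first claim follows by uniform approximation.

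For the second claim take $N=\lceil2^{R/(8k+4)}\rceil$. If $c_k$ is small, then
$A^{2k+1}\le C2^{R/2}$, so the assumption above holds for large $R$. Convolve each
$f_j$ in each variable with the Fej\'er kernel of degree $N$. This does not
increase $\|f_j\|_\Lip$, and changes $f_j$ uniformly by at most
$C(2r+1)^3N^{-1/2}\|f_j\|_\Lip$. Now integrate \eqref{factor} against $\nu$, apply
\eqref{cov} $k-1$ times, and decrease $c_k$ if necessary.
\end{proof}

\subsection{From overlap control to singularity of extremals}\label{sec-overlap}

\begin{proof}[Proof of Proposition \ref{prop-overlap}]
Under $\mu^\omega$, the ergodic theorem for $\nu$ gives
$\underline\phi^\omega=\varrho$. Under $\mu$ we may write
$\theta_{je_1}=2^j\omega_0'+\xi_{je_1}$, with $\omega'_0$ uniform and independent
of $\xi$. Given $\xi$, the terms $\cos2\pi(\theta_{je_1}-\omega_{je_1})$ are
centered and orthogonal. The average of the first $n^2$ terms thus has second
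moment at most $n^{-2}$. By the Borel-Cantelli lemma it tends to zero $\mu$-a.s.

So the tail event $A_\omega=\{\underline\phi^\omega>0\}$ has
$\mu^\omega(A_\omega)=1$ and $\mu(A_\omega)=0$. Both measures are Gibbs. Hence
$\pi(A_\omega|\eta)=1$ and $\pi(A_\omega|\eta')=0$ for
$\mu^\omega\otimes\mu$-a.e.\ $(\eta,\eta')$. Integration over $\omega$ gives
\eqref{glassy}. Finally $f=e^{2\pi{\rm i}\theta_0}$ has $\mu(f)=0$, and by Jensen's
inequality
$\mu(|\pi(f|\cdot)|^2)\ge\int|\mu^\omega(f)|^2\lambda(d\omega)\ge\varrho^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-villain}}

We use the classical splitting into spin waves and vortices \cite{Vil}. Represent
the angles in $[0,1)$. The finite-volume measure is the $\theta$-marginal of the
weight $e^{-\beta\|t\|_2^2/2}$, where $t=D\theta+n$ and $n$ is an integer
$1$-cochain of the relevant complex. By Lemma \ref{lem-exact}, $q=Dn$ ranges over
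all closed integer $2$-cochains. The cochain $D^*Gq$ is orthogonal to the range of
$D$ and satisfies $D(D^*Gq)=q$ and $\|D^*Gq\|_2^2=2E^\sw(q)$.

\emph{Wired boundary condition.} Here $\theta=0$ outside the interior of
$\Lambda_L$. By Lemma \ref{lem-exact}, $n=\sum_{\gamma\in\G}n_\gamma+Dk$ for a
unique integer $k\in C^0_{\rm w}$. Given $q$, the field
$Y=\theta+k-\sum_\gamma\psi^\sw_\gamma$ ranges over all real wired $0$-cochains,
and $t=DY+D^*Gq$. The weight factorizes as
$e^{-\beta\|DY\|_2^2/2}e^{-\beta E^\sw(q)}$, so $\theta$ has the law of $\xi$. By
Lemma \ref{lem-key} the wired measures converge to $\nu^\sw$, which is therefore a
Gibbs measure. So is its translate $\mu^\omega$ by any $\omega\in X$.

\emph{Free boundary condition.} We show that the free measures converge to
$\lambda*\nu^\sw$, whose Fourier coefficients are $1_{m(p)=0}\,\nu^\sw(\chi_m)$.
The free measures are invariant under $\theta_x\mapsto\theta_x+ap^x$ for all
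$a\in\R$. Hence $\chi_m$ has expectation zero if $m(p)\ne0$.

If $m(p)=0$, then $m=D^*J$ by \eqref{neutral}, and
$\chi_m(\theta)=e^{2\pi{\rm i}\langle J,t\rangle}$ for large $L$. For either
boundary condition, the pairs $(\theta,n)$ represent the group
$(C^0(\R)\times C^1(\Z))/\{(k,-Dk):k\in C^0(\Z)\}$. The map $t$ is a homomorphism
with compact kernel from this group onto $\bigcup_q(D^*Gq+DC^0(\R))$, so it sends
Haar measure to Haar measure. Thus $q$ has weight $e^{-\beta E^\sw(q)}$, and
$t-D^*Gq$ is an independent Gaussian with covariance $(1-D^*GD)/\beta$. For either
boundary condition the expectation of $\chi_m$ is therefore
\[
\exp\Big(-\frac{2\pi^2}\beta\big(\|J\|_2^2-\langle DJ,GDJ\rangle\big)\Big)\;
\mathbb E\prod_{\gamma\in\G}e^{2\pi{\rm i}\langle DJ,G\gamma\rangle}.
\]
By Lemmas \ref{lem-exact} and \ref{lem-cluster}, this has the same limit in both
cases, namely $\nu^\sw(\chi_m)$.

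So the free state is $\mu=\lambda*\nu^\sw=\int\mu^\omega\lambda(d\omega)$. The
first assertion follows from Lemmas \ref{lem-key} and \ref{lem-mixing}, and from
\eqref{haar} since $p^x\ne p^y$. The second follows from Lemma \ref{lem-key} and
Proposition \ref{prop-overlap}.\qed

\subsection{Proof of Theorem \ref{thm-finite}}\label{sec-finite}

Fix a large $\beta$.

\subsubsection{Positive transfer matrices}

Let $S=\{-28,\dots,28\}$. For integers $-12\le d\le4$ define matrices on $S$ by
\[
M_d(a,a')=e^{-\beta|d+5a-a'|}\,1_{|d+5a-a'|\le100}.
\]
Consider an integer $1$-cochain $n$ with \emph{digits}
$\sigma=n_3\in\{0,\dots,4\}$ and \emph{carries} $n_1,n_2\in S$. Since
\begin{equation}\label{carry}
(Dn)_{i3}(x)=\nabla_i\sigma(x)+5n_i(x)-n_i(x+e_3),
\end{equation}
its weight in the digit case is
\begin{equation}\label{hard}
e^{-\beta E^\dig(Dn)}=\prod_x\prod_{i=1,2}M_{\nabla_i\sigma(x)}\big(n_i(x),n_i(x+e_3)\big).
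\end{equation}

Every column of $M_d$ has sum at least $e^{-2\beta}$. A row which contains a zero
has sum at most $57e^{-45\beta}<e^{-2\beta}$. Let $\mathbf 1$ denote the matrix of
ones, let $U=I+\epsilon\mathbf 1$, and put
\[
\tilde M_d=UM_dU^{-1}=M_d+\epsilon(\mathbf 1M_d-M_d\mathbf 1)+O(\epsilon^2).
\]
At a zero entry of $M_d$, the coefficient of $\epsilon$ is the column sum minus the
row sum, which is positive. We can therefore fix $\epsilon>0$ such that all
$\tilde M_d$ are strictly positive. We also require that each strictly positive row
of each $M_d$ stays strictly positive after multiplication by $U^{-1}$.

Our model has digits $\sigma_x$ and variables $v_1(x),v_2(x)\in S$, with weights
\begin{equation}\label{soft}
\prod_x\prod_{i=1,2}\tilde M_{\nabla_i\sigma(x)}\big(v_i(x),v_i(x+e_3)\big).
\end{equation}
To obtain pair interactions, take the $5\times5$ matrix $V=I+\epsilon'\mathbf 1$
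and define $F_i$ by
\[
\tilde M_{\sigma'-p_i\sigma}(v,v')=\sum_{h=0}^4F_i(\sigma,v,v',h)V(h,\sigma').
\]
For small $\epsilon'>0$ the $F_i$ are strictly positive. The spin is
$\eta=(\sigma,v_1,v_2,h_1,h_2)$, and the transfer matrices are
\[
Q_i(\eta,\eta')=V(h_i,\sigma')\quad(i=1,2),\qquad
Q_3(\eta,\eta')=\prod_{i=1,2}F_i(\sigma,v_i,v_i',h_i).
\]
Summing over the variables $h$ gives back \eqref{soft}.

\subsubsection{The states $\mu^\omega$}

We use Birkhoff's theorem that products of matrices from a finite strictly positive
family contract the positive cone exponentially fast in the projective metric. In
particular, a bi-infinite sequence of such transfer matrices has a unique Gibbs
measure. It is a Markov chain which forgets distant spins and distant matrices
exponentially fast.

Call a pair consisting of a line in direction $e_3$ and an index $i\in\{1,2\}$ a
\emph{ladder}. We define $\mu^\omega$ in three steps.
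\begin{enumerate}
\item Sample $\xi$ from $\nu^\dig$. Put $\theta=\omega+\xi\in[0,1)^{\Z^3}$ and
$\sigma_x=\lfloor5\theta_x\rfloor$.
\item Given $\sigma$, sample $v$ independently on each ladder, from the unique
Gibbs measure for \eqref{soft}.
\item Given $\sigma$ and $v$, sample the $h_i(x)$ independently, with weights
$F_iV$.
\end{enumerate}
Since $\nabla_3\psi^\dig_\gamma$ is integer, $\theta_{x+e_3}=5\theta_x\bmod1$.
Hence $\theta_x=\sum_{j\geq0}5^{-j-1}\sigma_{x+je_3}$, and $\theta$ is a function
of the spins as required in Proposition \ref{prop-overlap}.

\begin{lemma}\label{lem-dlr}
For $\lambda$-a.e.\ $\omega$, the measure $\mu^\omega$ is Gibbs for $Q_1,Q_2,Q_3$.
\end{lemma}

\begin{proof}
Represent $\omega$ in $[0,1)$. Then $n^\omega=-D\omega$ is a bounded closed integer
cochain, with $n_3^\omega(x)=\lfloor5\omega_x\rfloor$ and
$\Theta n^\omega=\omega$. Under $\lambda$ these digits are i.i.d.\ uniform along
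each vertical line. So we may assume that the digit $2$ occurs infinitely often on
every downward half-line. By Fubini's theorem we may also assume that,
$\nu^\dig$-a.s., every $\omega_x+\xi_x$ is irrational.

\emph{Step 1: the model with hard constraints.} Let $\mathcal N_L$ be the set of
integer $1$-cochains $n$ such that $n-n^\omega$ is finitely supported,
$n_3\in\{0,\dots,4\}$, and $Dn\in C^2_{\rm w}(\Lambda_L)$. We claim that $D$ maps
$\mathcal N_L$ bijectively onto the closed integer cochains in
$C^2_{\rm w}(\Lambda_L)$.

Given $q=\sum\gamma$, let $n'=n^\omega+\sum n_\gamma$. Put $k=0$ above $\Lambda_L$,
and define $k(x)=\lfloor(n_3'(x)+k(x+e_3))/5\rfloor$ going downwards. Below
$\Lambda_L$ this recursion reaches $\{-1,0,1\}$, and it vanishes from the next
digit $2$ on. So $k$ is finitely supported, and $n=n'+Dk\in\mathcal N_L$ has
$Dn=q$. By Lemma \ref{lem-exact}, two preimages of $q$ differ by $Dk'$ with $k'$
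integer and finitely supported. At a highest point of the support of $k'$ their
digits would differ by a non-zero multiple of $5$. Hence $k'=0$, which proves the
claim.

Let $\rho_L$ be the probability on $\mathcal N_L$ with weights
$e^{-\beta E^\dig(Dn)}$. Under $\rho_L$ the contours of $Dn$ form the gas of
Section \ref{sec-gas}, and $\Theta n=\omega+\sum_\gamma\psi_\gamma^\dig\bmod1$.
Each $n$ is bounded, so \eqref{carry} gives $4\sup|n_i|\le112$. Thus the carries
lie in $S$. The set $\mathcal N_L$ is stable under changes of digits and carries in
the interior of $\Lambda_L$. So any limit point $\rho$ of $(\rho_L)$ satisfies the
DLR equations for \eqref{hard}. Since $\Theta n$ is continuous in the digits, it
has the law of $\omega+\xi$ under $\rho$. By irrationality, $\sigma$ has the same
law under $\rho$ as under $\mu^\omega$.

\emph{Step 2: good heights.} Contours interact only by exclusion, so a given family
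is contained in $\G$ with probability at most $\prod e^{-\beta|\gamma|/2}$. Summing
over the families which cover a finite set $A$ of plaquettes, we get
\[
\rho_L(Dn\ne0\text{ on all of }A)\le
e^{-\beta|A|/4}\prod_{\gamma\text{ meets }A}(1+e^{-\beta|\gamma|/4})
\le e^{(1-\beta/4)|A|}.
\]
The bound passes to $\rho$. Fix a site $x$ and measure heights from $x$. The digit
$\sigma_x$ enters the weights of four ladders, at height $0$ only. Call $\ell\ge1$
\emph{good} if \eqref{carry} vanishes at height $-\ell$ on all four. Any $j$ given
values of $\ell$ are all bad with probability at most $(4e^{1-\beta/4})^j$. Hence
$\rho$-a.s.\ infinitely many $\ell$ are good.

\emph{Step 3: the law of one digit.} Let $\mathcal H_\ell$ be generated by all
variables except $\sigma_x$ and the carries of the four ladders at heights in
$(-\ell,\ell)$. On one of these ladders, let $d_j$ be the value of $\nabla_i\sigma$
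and $a_j$ the carry at height $j$. Given $\mathcal H_\ell$, the law of $\sigma_x$
is proportional to the product over the four ladders of
\[
(M_{d_{-\ell}}\cdots M_{d_{\ell-1}})(a_{-\ell},a_\ell)=
\big(M_{d_{-\ell}}(a_{-\ell},\cdot)U^{-1}\big)\,
\tilde M_{d_{-\ell+1}}\cdots\tilde M_{d_{\ell-1}}\,U(\cdot,a_\ell).
\]
If $\ell$ is good, then $|d_{-\ell}+5a_{-\ell}-a'|\le56$ for all $a'\in S$. The row
$M_{d_{-\ell}}(a_{-\ell},\cdot)$ is then strictly positive, and so are both end
vectors on the right. By Birkhoff's theorem, along the good $\ell$ the conditional
law converges to the law proportional to
\begin{equation}\label{onedigit}
\prod_{\text{four ladders}}\mathbf l\,\tilde M_{d_0}\,\mathbf r .
\end{equation}
Here $\mathbf l$ and $\mathbf r$ are the limiting directions of the half-infinite
products below and above height $0$. They depend only on the digits other than
$\sigma_x$. By backward martingale convergence, \eqref{onedigit} is the law of
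$\sigma_x$ given $\bigcap_\ell\mathcal H_\ell$. It is therefore also its law given
the other digits, under $\rho$ and hence under $\mu^\omega$.

\emph{Step 4: conclusion.} Under $\mu^\omega$, given $\sigma$, the variables $v$ at
heights $0$ and $1$ of one of the four ladders have law
$\mathbf l(v)\tilde M_{d_0}(v,v')\mathbf r(v')/(\mathbf l\tilde M_{d_0}\mathbf r)$.
Given these four pairs, the law of the remaining $v$ does not depend on $\sigma_x$.
In Bayes' formula the denominators cancel against \eqref{onedigit}. So $\sigma_x$
has the conditional law prescribed by \eqref{soft}. Each $v_i(x)$ does so by
construction. Multiplying by the conditional probabilities of the variables $h$
replaces each factor $\tilde M$ by $F_iV$. Thus the DLR equation for $Q_1,Q_2,Q_3$
holds for every single variable. For strictly positive weights this implies all
DLR equations \cite[Theorem 1.33]{Geo}.
\end{proof}

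By Lemmas \ref{lem-key} and \ref{lem-dlr} and Proposition \ref{prop-overlap},
$\mu=\int\mu^\omega\lambda(d\omega)$ is a glassy Gibbs measure. It is
translation-invariant by construction.

\subsubsection{Exponential mixing}

Let $f_1,\dots,f_k$ be observables and let $R$ be large. After averaging over the
conditionally independent variables $h$, we may assume that the $f_j$ depend on
$\sigma$ and $v$ only. Let $r=\lfloor c_kR\rfloor$, with $c_k$ from Lemma
\ref{lem-mixing}. By the exponential forgetting along ladders there are functions
$g_j$ of the digits in $\Lambda_r$, with $|g_j|\le\sup|f_j|$, such that
\[
\mu(f_j|\sigma)=g_j+O(e^{-cr}),\qquad
\mu\Big(\prod_jf_j\circ\tau_{x_j}\Big|\sigma\Big)=\prod_jg_j\circ\tau_{x_j}+O(e^{-cr}),
\]
where $c$ depends only on the matrices $\tilde M_d$.

Regard $g_j$ as a function of $(\theta_x)_{x\in\Lambda_r}$. Convolve it in each
variable with the uniform law on $[-s,s]$, where $s=e^{-c_kR/(2k)}$. The result has
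Lipschitz norm $O(1/s)$. It equals $g_j$ unless some $\theta_x$, $x\in\Lambda_r$,
is within $s$ of $\frac15\Z$. As each $\theta_x$ is uniform, this has probability
at most $10s(2r+1)^3$. By Lemma \ref{lem-mixing}, the left side of \eqref{mix} is
\[
O\big(e^{-cr}+sr^3+s^{-k}e^{-c_kR}\big).
\]
This decays exponentially in $R$, at a rate independent of the $f_j$.\qed

\subsection{Proof of Theorem \ref{thm-cos}}

We use Ginibre's inequality in the form given by Messager, Miracle-Sol\'e and
Pfister \cite{MMP}. Consider finitely many rotators with weight
$\exp\sum_jJ_j\cos2\pi(\langle m_j,\theta\rangle-a_j)$, where $J_j\ge0$ and the
$m_j$ are integer vectors. Then, for integer $m$, the expectation of
$\cos2\pi(\langle m,\theta\rangle-a)$ is largest when $a$ and all $a_j$ vanish.

In any volume, the wired expectation of $\chi_m$ therefore dominates the modulus of
its expectation under every boundary condition. In particular it decreases with the
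volume. So the wired measures converge to a translation-invariant Gibbs measure
$\nu$, and $|\nu'(\chi_m)|\le\nu(\chi_m)$ for all $m$ and all Gibbs measures
$\nu'$. Hence $\nu$ is extremal, and thus mixing of all orders. By Lemma
\ref{lem-mixing} and Proposition \ref{prop-overlap}, the theorem holds for
$\mu=\lambda*\nu$ once we show that $\nu(\|\theta_0\|)\to0$ as $\beta\to\infty$.

In a wired box write $t=D\theta+n$, with $n$ integer and
$t\in[-\frac12,\frac12)$ on every edge. Let $Z_A$ be the partition function with
the edges of a set $A$ removed. All Fourier coefficients of $W$ are non-negative.
Keeping only the constant one on $A$ gives $Z\ge(\int W)^{|A|}Z_A$. For
$0<a\le\frac12$ it follows that
\begin{equation}\label{badedges}
\mathbb P(|t|\ge a\text{ on all of }A)\le\epsilon_a^{|A|},\qquad
\epsilon_a:=\frac{W(a)}{\int W}\xrightarrow[\beta\to\infty]{}0 .
\end{equation}
In particular $\mathbb E|\Theta t(0)|\to0$, uniformly in $L$.

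The coefficients of $D$ on a plaquette have absolute sum at most $10$. So
$q=Dn=Dt$ satisfies $|q|\le5$, and every plaquette with $q\ne0$ has an edge with
$|t|\ge\frac1{10}$. An edge lies in four plaquettes. For large $\beta$,
\eqref{badedges} shows that a given $\gamma$ is a contour of $q$ with probability
at most $(4\epsilon_{1/10}^{1/20})^{|\gamma|}$. Hence the contours of $q$ satisfy
\eqref{peierls} for some $\delta(\beta)\to0$. Finally
$n=\sum_\gamma n_\gamma+Dk$ with $k$ integer, so that
\[
\theta=\Theta n-\Theta t=\sum_\gamma\psi^\dig_\gamma-\Theta t\pmod1 .
\]
By Lemma \ref{lem-local}, $\mathbb E\|\theta_0\|\to0$ uniformly in $L$.\qed

\end{document}
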